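\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\smin}{s_{\min}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
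\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{A sharp H\"ormander theorem for rough and stochastic parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many space derivatives are gained by a degenerate parabolic equation in H\"ormander form, with coefficients measurable in time and with transport noise given by an arbitrary weakly geometric H\"older rough path. The gain is the reciprocal of an exponent defined by Lie brackets of the diffusion fields taken at different times. Finiteness of this exponent is therefore necessary and sufficient for a subelliptic estimate. It also implies local hypoellipticity for distributional solutions.

For time-independent vector fields and a Brownian or fractional Brownian driver we compute the exponent. This gives hypoellipticity, with the optimal gain, for stochastic PDEs under the full local H\"ormander condition.
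\end{abstract}

\tableofcontents

\section{Introduction}

On $(0,T)\times\R^d$ we study the linear rough partial differential equation
\begin{equation}\label{eq:RPDE}
du_t=(\cL_t^*u_t+f_t)\,dt+\sum_{j=1}^n\Gamma_j^*u_t\,d\bZ^j_t,
\end{equation}
where
\[
\cL_t=\frac12\sum_{k=1}^m\sigma_k(t)^2+b(t)+\sum_{k=1}^m a_k(t)\sigma_k(t)+a_0(t),\qquad \Gamma_j=\beta_j+\mu_j .
\]
Here $\sigma_k,b,\beta_j$ are vector fields, viewed as first order operators, $a_k,\mu_j$ are real functions, and the star denotes the formal adjoint. All coefficients are bounded together with all their space derivatives. The coefficients of $\cL_t$ are only measurable in time, and those of $\Gamma_j$ do not depend on time. The driver $\bZ$ is a weakly geometric $\alpha$-H\"older rough path, for any $\alpha\in(0,1)$. Thanks to the lower order terms, the equation without stars is also of the form \eqref{eq:RPDE}, with $-b,-\beta$ in place of $b,\beta$.

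When $f$, $a_k$ and $\mu_j$ vanish, \eqref{eq:RPDE} is the Fokker--Planck equation of the rough stochastic differential equation
\begin{equation}\label{eq:RSDE}
dX_t=\Big(b+\frac12\sum_k(\nabla\sigma_k)\sigma_k\Big)(X_t)\,dt+\sigma(X_t)\,dB_t+\beta(X_t)\,d\bZ_t
\end{equation}
of Friz, Hocquet and L\^e \cite{FHL}. For Brownian $\bZ$ it describes conditional laws under a common noise, and with the terms $\mu_j$ it includes the Zakai equation of filtering. Bugini, Coghi and Nilssen \cite{BCN} proved that $X_t$ has a smooth density if $\alpha\in(\frac13,\frac12]$, the path $Z$ is H\"older rough, and H\"ormander's condition holds at the starting point. One of their stated motivations is the smoothing effect of \eqref{eq:RPDE} itself.

We answer three questions about this effect: which equations \eqref{eq:RPDE} gain derivatives, how many they gain, and whether the gain is local, as in H\"ormander's theorem \cite{Hor}.

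Let $\Phi_{s,t}$ be the flow of $dx=b(t,x)\,dt+\beta(x)\,d\bZ_t$, and let $\sigma_k^{s,t}=\Phi_{s,t}^*\sigma_k(t)$ be the diffusion field at time $t$ pulled back to time $s$. Write $[V_1,\dots,V_r]=[V_1,[V_2,\dots,V_r]]$ and $[V]=V$. For $I=[s,s+\delta]$ and $x,\xi\in\R^d$, put
\begin{equation}\label{eq:Lambda}
\Lambda_N(I,x,\xi)^2=\sum_{r=1}^N\sum_{k_1,\dots,k_r}\int_{I^r}\big|\xi\cdot[\sigma_{k_1}^{s,t_1},\dots,\sigma_{k_r}^{s,t_r}](x)\big|^2dt_1\cdots dt_r .
\end{equation}
Each field in the bracket has its own time variable.

\begin{defn}
Condition $(\mathrm H_\kappa)$ holds on $I_0\times O$ if there are $N$ and $c>0$ such that
\[
\Lambda_N(I,x,\xi)\ge c\,|I|^\kappa|\xi|\qquad\text{for all compact intervals } I\subset I_0,\ x\in O,\ \xi\in\R^d .
\]
The \emph{bracket exponent} $\kappa(z)\in[\frac12,\infty]$ at $z\in(0,T)\times\R^d$ is the infimum of those $\kappa$ for which $(\mathrm H_\kappa)$ holds near $z$.

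The \emph{gain} $\eps(z)$ is the supremum of those $\eps\ge0$ for which there are a neighbourhood $Q$ of $z$ and a constant $C$ such that
\begin{equation}\label{eq:sub}
\|u\|_{L^2H^\eps}\le C\big(\|f\|_{L^2L^2}+\|u\|_{L^2L^2}\big)
\end{equation}
whenever $u,f$ satisfy \eqref{eq:RPDE}, have compact support in $Q$, and are bounded with all their space derivatives.
\end{defn}

Our main result needs no further assumption on the coefficients or on the driver.

\begin{thm*}[see Theorems \ref{thm:hypo} and \ref{thm:sharp}]
At every point $z$,
\[
\eps(z)=\frac1{\kappa(z)} .
\]
In particular, an estimate \eqref{eq:sub} with $\eps>0$ holds near $z$ if and only if $\kappa(z)<\infty$. In that case every distributional solution gains any number $\eps<1/\kappa(z)$ of derivatives over $f$ near $z$, and it is smooth in space there if $f$ is.
\end{thm*}

Suppose now that $b$ and $\sigma_k$ do not depend on time. Consider the brackets
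\begin{equation}\label{eq:brackets}
[F_1,\dots,F_l,\sigma_k],\qquad l\ge0,\quad F_i\in\{\sigma_1,\dots,\sigma_m,\beta_1,\dots,\beta_n,b\}.
\end{equation}
H\"ormander's condition at $x$, in the form used in \cite{BCN}, says that they span $\R^d$ at $x$. For $H\in(0,1)$, define the weight of a bracket by counting $\frac12$ for each $\sigma_k$, $H$ for each $\beta_j$ and $1$ for each $b$. Let $r_H(x)$ be the least $r$ such that the brackets of weight at most $r$ span $\R^d$ at $x$, with $r_H(x)=\infty$ if there is none.

\begin{thm*}[see Theorem \ref{thm:auto} and Corollary \ref{cor:SPDE}]
If $Z$ is $\theta$-H\"older rough with $\theta<\min(2\alpha,1)$, then $\eps(t,x)>0$ if and only if H\"ormander's condition holds at $x$. For almost every path of a fractional Brownian motion with Hurst index $H\in(\frac14,\frac12]$,
\[
\eps(t,x)=\frac1{r_H(x)}\qquad\text{for all }(t,x).
\]
\end{thm*}

Thus, for a stochastic PDE, a transport noise field inside a bracket counts exactly as much as a diffusion field.

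\begin{rmk}\label{rmk:example}
Near the origin of $\R^2$ take $\sigma=\partial_1$, $\beta=x_1\partial_2$ and $b=g(t)x_1\partial_2$, and put $Y_t=Z_t+\int_0^tg$. Then $\sigma^{s,t}=\partial_1-(Y_t-Y_s)\partial_2$, so $\min_{|\xi|=1}\Lambda_N(I,x,\xi)$ is comparable to $\min_{c\in\R}\|Y-c\|_{L^2(I)}$. The gain is $\frac23$ for Kolmogorov's equation, where $Y_t=t$, and it is $1$ for Brownian $Y$.

If $Z=0$ and $g(t)=\operatorname{sign}\sin(e^{1/|t-t_0|})$, the gain at time $t_0$ is zero. Yet $\sigma$ and $[b(t),\sigma]$ are orthonormal for almost every $t$. So a spanning condition at equal times which involves the drift is not sufficient.
\end{rmk}

For operators with smooth coefficients, the optimal gain under the bracket condition is due to Rothschild and Stein \cite{RS}. Fefferman and Phong \cite{FP} characterised subelliptic estimates for self-adjoint operators. Much less is known when the dependence on time is irregular. Cattiaux and Mesnager \cite{CaM} treated H\"older continuous coefficients by Malliavin calculus. Krylov \cite{Kr1} proved hypoellipticity for measurable coefficients when the diffusion fields alone generate the tangent space; see also \cite{Bra}. He points out that his method does not reach the drift, and he asks for a probabilistic proof. Our argument is probabilistic and includes the drift, and Proposition \ref{prop:krylov} shows that it covers his condition. To our knowledge the main theorem is new even when $\bZ=0$.

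For Brownian $\bZ$, smoothness of conditional laws goes back to Bismut and Michel \cite{BM} and to Kusuoka and Stroock \cite{KS84}. Chaleyat-Maurel and Michel \cite{CM} stated a hypoellipticity theorem for measure-valued solutions under a global bracket condition. Krylov \cite{Kr2} reports a missing step in their argument. He proves local hypoellipticity for distributional solutions, again with brackets of the diffusion fields only. He also allows random, time-dependent $\beta$, which we do not consider. Kinetic stochastic PDEs are treated in \cite{PP}, and sharp gradient bounds for the Zakai equation with $\beta=0$ in \cite{CLL}.

Our proof starts from the usual conjugation by the flow, which removes $b$ and $\beta$. A pigeonhole argument on Gram determinants then finds, in every short interval, a subinterval on which the diffusion is well approximated by a nondegenerate process on a free nilpotent group. There we integrate by parts only a small fraction of the gradient, and we repeat this many times. No negative moments of a Malliavin matrix are needed, which is why the exponent comes out sharp. For the converse, the same approximation shows that small brackets confine the diffusion to a thin semialgebraic set. We borrow nilpotent lifting from \cite{RS,KS87}, integration by parts with a remainder from Hairer and Mattingly \cite{HM}, and the estimate of near-critical values from Yomdin \cite{Yom}.

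Section \ref{sec:prelim} fixes the setting and removes the rough term. Section \ref{sec:nil} constructs the nilpotent approximation, and Section \ref{sec:grad} derives the gradient bounds. The main theorems are proved in Section \ref{sec:hor}, with two lemmas deferred to the appendices.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
Implicit constants in $\lesssim$ may depend on the coefficients and on fixed parameters. They never depend on the interval, the base point or the function being estimated. A quantity is $O(\delta^\infty)$ if it is $O(\delta^q)$ for every $q$. The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, and $L^2H^\nu=L^2((0,T);H^\nu(\R^d))$. We write $\cB$ for the class of Borel functions of $(t,x)$ which are bounded with all their $x$-derivatives.

Linear maps carry the operator norm. For a linear map $A$ into $\R^d$, set $\smin(A)=\min_{|\xi|=1}|A^\top\xi|$. This is the distance from $A$ to the maps of rank less than $d$. The pull-back of a vector field is $\Phi^*V=(\nabla\Phi)^{-1}V\circ\Phi$.

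\subsection{Rough paths and flows}
Let $p=\lfloor1/\alpha\rfloor$. For a word $w$ in the letters $1,\dots,n$, let $\bZ^w_{s,t}$ be the corresponding iterated integral, with $\bZ^\emptyset=1$. We add a letter $0$ for time, by $\bZ^{w0w'}_{s,t}=\int_s^t\bZ^w_{s,r}\bZ^{w'}_{r,t}\,dr$. Let $|w|$ be the length of $w$, and let $\|w\|_\alpha$ count $1$ for each letter $0$ and $\alpha$ for each other letter. Chen's relation holds, and
\begin{equation}\label{eq:sig}
|\bZ^w_{s,t}|\lesssim|t-s|^{\|w\|_\alpha}.
\end{equation}

The flow $\Psi_{s,t}$ of $dx=\beta(x)\,d\bZ$ consists of diffeomorphisms. Their derivatives of each positive order, and those of their inverses, are uniformly bounded and continuous in time \cite[Chapter 11]{FV}. If $\Upsilon_t$ is the flow from time $0$ of the field $\Psi_{0,t}^*b(t)\in\cB$, then $\Phi_{0,t}=\Psi_{0,t}\circ\Upsilon_t$ and $\Phi_{s,t}=\Phi_{0,t}\circ\Phi_{0,s}^{-1}$. Define
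\[
\cT_{s,t}\phi=\exp\Big(\sum_j\int_s^t\mu_j(\Psi_{s,r})\,d\bZ^j_r\Big)\,\phi\circ\Psi_{s,t},\qquad \cU_t\phi=(\cT_{0,t}\phi)\circ\Upsilon_t .
\]
Then $\cT_{s,r}\cT_{r,t}=\cT_{s,t}$, and $\cU_t^{\pm1}$ is bounded on each $H^\nu$, uniformly in $t$.

We use two consequences of the Euler estimates for rough differential equations \cite[Chapter 10]{FV}, applied to the flow and its derivatives. Both hold in every $C^k_b$ norm. First, uniformly for $\phi$ in bounded subsets of $C_b^\infty$,
\begin{equation}\label{eq:euler1}
\cT_{s,t}\phi=\sum_{|w|\le p,\ 0\notin w}\bZ^w_{s,t}\,\Gamma_w\phi+O(|t-s|^{(p+1)\alpha}),\qquad\Gamma_{j_1\dots j_r}=\Gamma_{j_1}\cdots\Gamma_{j_r}.
\end{equation}
Second, suppose that $\beta_0:=b$ does not depend on time. For a vector field $V\in C_b^\infty$ and $M\ge p$,
\begin{equation}\label{eq:euler2}
\Phi_{s,t}^*V=\sum_{|w|\le M}\bZ^w_{s,t}\,\ad_wV+O(|t-s|^{M\alpha}),\qquad\ad_{j_1\dots j_r}V=[\beta_{j_1},\dots,\beta_{j_r},V].
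\end{equation}

\subsection{Distributional solutions}
As in \cite{BG}, solutions are defined through a Davie expansion.

\begin{defn}\label{def:sol}
Let $Q=I_0\times O$ be an open cylinder and $f\in L^2_{\rm loc}H^\nu_{\rm loc}(Q)$ for some $\nu\in\R$. A weakly continuous $u:I_0\to\mathcal D'(O)$ solves \eqref{eq:RPDE} on $Q$ if, for each compact cylinder $I\times K\subset Q$, there are $k\in\mathbb N$, $\vartheta>1$ and a continuous increasing function $\omega$ such that
\[
\Big|\langle u_t,\phi\rangle-\sum_{|w|\le p,\ 0\notin w}\bZ^w_{s,t}\langle u_s,\Gamma_w\phi\rangle-\int_s^t\langle\cL_r^*u_r+f_r,\phi\rangle dr\Big|\le(\omega_t-\omega_s)^\vartheta|\phi|_{C_b^k}
\]
for all $s\le t$ in $I$ and all smooth $\phi$ supported in $K$.
\end{defn}

By the Banach--Steinhaus theorem, such a $u$ is locally bounded in some $H^{-k}$.

\begin{prop}\label{prop:reduce}
Put $v_t=(\cU_t^{-1})^*u_t$ and $g_t=(\cU_t^{-1})^*f_t$. Then $u$ solves \eqref{eq:RPDE} near $(t_0,\Phi_{0,t_0}(y_0))$ if and only if, near $(t_0,y_0)$,
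\begin{equation}\label{eq:red}
\partial_tv=\cA_t^*v+g,\qquad\cA_t=\frac12\sum_kU_k(t)^2+\sum_kc_k(t)U_k(t)+c_0(t).
\end{equation}
Here $U_k(t)=\Phi_{0,t}^*\sigma_k(t)$, and $U_k,c_k\in\cB$. The two equations have the same bracket exponent and the same gain at corresponding points.
\end{prop}

\begin{proof}
We claim that Definition \ref{def:sol} is locally equivalent to
\begin{equation}\label{eq:transported}
\langle u_t,\phi_t\rangle=\langle u_s,\phi\rangle+\int_s^t\langle\cL_r^*u_r+f_r,\phi_r\rangle dr,\qquad\phi_r=\cT_{s,r}^{-1}\phi .
\end{equation}
Apply the definition on $[r,r']$ to $\phi_{r'}$, and use $\phi_r=\cT_{r,r'}\phi_{r'}$ and \eqref{eq:euler1}. Summing over a partition of $[s,t]$ and letting the mesh tend to zero gives \eqref{eq:transported}. Conversely, replace $\phi$ by $\cT_{s,t}\phi$ in \eqref{eq:transported} and use \eqref{eq:euler1}. This gives the definition with $\vartheta=\min((p+1)\alpha,1+\alpha)$ and $\omega_t=C\int^t(1+\|\zeta f_r\|_{H^\nu})dr$, where $\zeta$ is a cutoff.

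Conjugation by $\cT_{0,t}$ turns a vector field $V$ into $\Psi_{0,t}^*V$ plus a function. The further change of variables $\Upsilon_t$ is Lipschitz in time, and by the chain rule it cancels the drift $\Psi_{0,t}^*b$. So \eqref{eq:transported} is equivalent to \eqref{eq:red}.

The gains agree because $\cU_t^{\pm1}$ is bounded on Sobolev spaces. Finally, $U_k(t)=\Phi_{0,s}^*\sigma_k^{s,t}$, and pull-back commutes with brackets. Hence $\Lambda_N(I,\Phi_{0,s}(y),\xi)$ for \eqref{eq:RPDE} equals $\Lambda_N(I,y,\nabla\Phi_{0,s}(y)^\top\xi)$ for \eqref{eq:red}.
\end{proof}

Until Section \ref{sec:compute} we work with \eqref{eq:red}. For this equation $\Lambda_N$ is formed from the brackets $[U_{k_1}(t_1),\dots,U_{k_r}(t_r)]$, so $(\mathrm H_\kappa)$ is invariant under time reversal.

\subsection{Preliminaries on diffusions and Malliavin calculus}
We allow the $c_k$ in \eqref{eq:red} to be square matrices, acting on vector-valued functions. Let $B$ be an $m$-dimensional Brownian motion, and let $X=X^{s,x}$ and $M$ solve
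\begin{align*}
dX_t&=\sum_kU_k(t,X_t)\,dB^k_t+\frac12\sum_k\big((\nabla U_k)U_k\big)(t,X_t)\,dt,&X_s&=x,\\
dM_t&=M_t\Big(\sum_kc_k(t,X_t)\,dB_t^k+c_0(t,X_t)\,dt\Big),&M_s&=\Id .
\end{align*}
Put $J_t=\nabla_xX_t$ and $P_{s,t}\phi(x)=\E[M_t\phi(X_t)]$.

The following facts are standard and need no regularity in time; see \cite[Chapter 4]{Kun} and \cite[Sections 1.5, 2.2, 2.3]{Nua}. The variables $X_t-x$, $J_t^{\pm1}-\Id$, $M_t-\Id$ and $\nabla_xM_t$ are $O(|t-s|^{1/2})$ in every $L^q(\Omega)$. The variables $X_t-x$ and $M_t$ are bounded in every Malliavin space $\bD^{1,q}$, and
\[
\bD^k_rX_t=J_tJ_r^{-1}U_k(r,X_r),\qquad s\le r\le t .
\]
The divergence $\bD^*$ satisfies $\E\langle\bD F,h\rangle=\E[F\,\bD^*h]$ and $\|\bD^*h\|_q\lesssim\|h\|_{\bD^{1,q}}$ for $1<q<\infty$. The operators $P_{s,t}$ preserve $C_b^\infty$ and the Schwartz class. They satisfy $P_{s,r}P_{r,t}=P_{s,t}$ and, in integrated form,
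\begin{equation}\label{eq:kolm}
\partial_tP_{s,t}=P_{s,t}\cA_t,\qquad\partial_sP_{s,t}=-\cA_sP_{s,t}.
\end{equation}

\begin{lemma}\label{lem:P}
\begin{enumerate}
\item[(i)] For $\phi\ge0$ we have $\int\E\phi(X_t^{s,x})\,dx\lesssim\int\phi$.
\item[(ii)] Let $\jmath\phi=(\partial^\gamma\phi)_{|\gamma|\le l}$. Then $\jmath P_{s,t}=\tilde P_{s,t}\jmath$, where $\tilde P$ is built from the same $U_k$ and from larger matrices $\tilde c_k\in\cB$.
\item[(iii)] After time reversal, $P_{s,t}^*$ is an operator of the same type, with the same $U_k$. Both $P_{s,t}$ and $P_{s,t}^*$ are uniformly bounded on each $H^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $c_k=0$, integrate the second equation in \eqref{eq:kolm} over $\R^d$, and apply Gronwall's lemma, using that $\cA_s^*1$ is bounded.

For (ii), the Leibniz rule gives $\jmath U_k=(U_k+A_k)\jmath$ with matrices $A_k\in\cB$. So $\jmath\cA_t=\tilde\cA_t\jmath$ with $\tilde\cA_t$ of the same form as $\cA_t$. By \eqref{eq:kolm}, $\tilde P_{s,r}\jmath P_{r,t}\phi$ does not depend on $r$.

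The first claim in (iii) follows in the same way, since $\cA_t^*$ has the same form as $\cA_t$. Boundedness on $L^2$ follows from (i), and on $H^l$ from (ii). Duality and interpolation give all $\nu$.
\end{proof}

\section{Nilpotent approximation}\label{sec:nil}

Fix an integer $N\ge2$ and let $D_0=d\cdot\#\{\gamma\in\mathbb N_0^d:|\gamma|\le5N\}$. We first separate the time and space variables. The key point is property (i) below: the time profiles remain quantitatively independent on each of several consecutive intervals.

\begin{lemma}\label{lem:good}
Let $\eta\in(0,1)$ and $L\ge1$. Let $I$ be an interval of sufficiently small length $\delta$, and let $x\in\R^d$. There are an interval $I'\subset I$ with $|I'|\gtrsim\delta$, orthonormal functions $e^1,\dots,e^D\in L^2(I';\R^m)$ with $D\le D_0$, and a function $\rho\ge1+|e|$ with $\int_{I'}\rho^2\lesssim1$, such that the following hold.
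\begin{enumerate}
\item[(i)] On each of the $L$ equal parts of $I'$, the Gram matrix of $e^1,\dots,e^D$ is at least $\frac12\delta^\eta\Id$.
\item[(ii)] Put $E_i=\sum_k\int_{I'}e^i_k(t)U_k(t)\,dt$ and $R_k(t)=U_k(t)-\sum_ie_k^i(t)E_i$. Then $E_i=O(\delta^{1/2})$ in every $C_b^l$ norm, and
\[
|\partial^\gamma R_k(t,y)|\le\rho(t)\big(\delta^N+|y-x|^{4N}\big),\qquad|\gamma|\le N,\ t\in I',\ y\in\R^d .
\]
\end{enumerate}
If $L=1$, then $I'=I$.
\end{lemma}

\begin{proof}
Let $\psi^1,\dots,\psi^{D_0}$ be the $\R^m$-valued functions $t\mapsto(\partial^\gamma U_k^l(t,x))_k$, where $|\gamma|\le5N$ and $l\le d$. Let $G(I')$ be their Gram matrix on $I'$, and put $\hat G(I')=G(I')+\delta^{2N+1}\Id$.

Start with $I'=I$. Whenever one of the $L$ equal parts $I''$ of $I'$ satisfies $\det\hat G(I'')<\delta^\eta\det\hat G(I')$, replace $I'$ by $I''$. For small $\delta$ all these determinants lie in $[\delta^{(2N+1)D_0},1]$. The procedure therefore stops after at most $(2N+1)D_0/\eta$ steps, and $|I'|\gtrsim\delta$.

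For each part $I''$ of the final interval, the eigenvalues of $\hat G(I')^{-1}\hat G(I'')$ lie in $(0,1]$ and have product at least $\delta^\eta$. Hence
\begin{equation}\label{eq:gram}
\hat G(I'')\ge\delta^\eta\hat G(I').
\end{equation}
Take an orthonormal eigenbasis of $G(I')$, and let $a^1,\dots,a^D$ be its elements with eigenvalues $\lambda_i\ge\delta^{2N}$. Set $e^i=\lambda_i^{-1/2}\sum_ja^i_j\psi^j$. On the span of the $a^i$, inequality \eqref{eq:gram} gives $G(I'')\ge(\delta^\eta-\delta)G(I')$. This proves (i).

The bound on $E_i$ is the Cauchy--Schwarz inequality. For $|\gamma|\le5N$, the function $t\mapsto(\partial^\gamma R_k^l(t,x))_k$ is the component of some $\psi^j$ orthogonal to all the $e^i$. So its norm in $L^2(I')$ is at most $\delta^N$. Moreover, each space derivative of $R_k(t)$ is $O(1+|e(t)|)$ on $\R^d$. Taylor's formula gives (ii) with
\[
\rho(t)=C\Big(1+|e(t)|+\delta^{-N}\sum_{|\gamma|\le5N}|\partial^\gamma R(t,x)|\Big).\qedhere
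\]
\end{proof}

We keep these objects for the rest of the section and write $I'=[s',t']$. Let $\mathbb T$ be the tensor algebra on generators $Y_1,\dots,Y_D$, truncated above degree $N$, with the words as an orthonormal basis. Let $\fg=\fg_1\oplus\dots\oplus\fg_N\subset\mathbb T$ be the free nilpotent Lie algebra. Define a linear map $\pi$ from $\mathbb T$ to differential operators by
\[
\pi(Y_{i_1}\cdots Y_{i_r})=E_{i_1}\cdots E_{i_r},\qquad0\le r\le N .
\]
It sends $\fg$ to vector fields, and we define $\pi_y:\fg\to\R^d$ by $\pi_yv=\pi(v)(y)$. The operator $\pi(v)\pi(v')-\pi(vv')$ involves only products of more than $N$ fields $E_i$. Its coefficients are therefore $O(\delta^{N/2}|v||v'|)$ in every $C_b^l$ norm.

Put $e_k(t)=\sum_ie^i_k(t)Y_i\in\fg_1$, so that $U_k(t)=\pi(e_k(t))+R_k(t)$. Let $S_t\in\exp\fg$ be the truncated Stratonovich signature of the martingale $\sum_k\int_{s'}^te_k\,dB^k$. Define $\Theta_t:\fg\to\fg$ by $\Theta_tv=S_tvS_t^{-1}$. Then
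\begin{equation}\label{eq:lift}
dS=\sum_kSe_k\,dB^k+\frac12\sum_kSe_k^2\,dt,\qquad d\Theta=\sum_k\Theta\ad_{e_k}dB^k+\frac12\sum_k\Theta\ad_{e_k}^2dt .
\end{equation}
Since $\int_{I'}|e|^2=D\le D_0$, the variables $S_t$, $\log S_t$ and $\Theta_t^{\pm1}$ are bounded in $\bD^{1,q}$ by constants depending only on $q,N,d$.

\begin{prop}\label{prop:approx}
Let $|y-x|\le\delta^{1/4}$, and start $X$ and $J$ from $(s',y)$. For $\xi\in\R^d$, $t\in I'$ and $q<\infty$,
\begin{gather}
|\pi_y^\top\xi|\lesssim\Lambda_N(I',y,\xi)\lesssim|\pi_y^\top\xi|+\delta^N|\xi|,\label{eq:appA}\\
\big\|J_t^{-1}U_k(t,X_t)-\pi_y\Theta_te_k(t)\big\|_q\lesssim\rho(t)\,\delta^{N/2},\label{eq:appB}\\
\big\|X_t-(\pi(S_t)\id)(y)\big\|_q\lesssim\delta^{N/2}.\label{eq:appC}
\end{gather}
\end{prop}

\begin{proof}
The brackets $[Y_{i_1},\dots,Y_{i_r}]$ span $\fg$. So $|\pi_y^\top\xi|^2$ is comparable to the sum of the squares of the numbers $\xi\cdot[E_{i_1},\dots,E_{i_r}](y)$, $r\le N$. These numbers are the Fourier coefficients of $\xi\cdot[U_{k_1}(t_1),\dots,U_{k_r}(t_r)](y)$ in the orthonormal system $e^{i_1}\otimes\dots\otimes e^{i_r}$. Bessel's inequality gives the first half of \eqref{eq:appA}. For the second half, substitute $U_k=\pi(e_k)+R_k$. By Lemma \ref{lem:good}(ii), every term containing some $R_k$ is $O(\delta^N|\xi|)$ in $L^2((I')^r)$.

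We prove the other two estimates together, using the following notation.
\begin{center}
\begin{tabular}{c|ccccc}
&$v$ in&$e\cdot v$&$U\cdot F$&$\iota(v)$&$\ell_t(F)$\\\hline
for \eqref{eq:appB}&$\fg$&$[e,v]$&$[U,F]$&$\pi(v)$&$J_t^{-1}F(X_t)$\\
for \eqref{eq:appC}&$\mathbb T$&$ev$&$UF$&$\pi(v)\id$&$F(X_t)$
\end{tabular}
\end{center}
In both cases It\^o's formula gives
\[
d\ell_t(F)=\sum_k\ell_t(U_k\cdot F)\,dB^k+\frac12\sum_k\ell_t\big(U_k\cdot(U_k\cdot F)\big)\,dt .
\]
Let $|v|\le1$. At a point $y'$, the function $U_k\cdot\iota(v)-\iota(e_k\cdot v)$ and its gradient are bounded by $C\rho(t)(\delta^{N/2}+|y'-x|^{4N})$. It follows that $U_k\cdot(U_k\cdot\iota(v))-\iota(e_k\cdot(e_k\cdot v))$ obeys the same bound with $\rho^2$ in place of $\rho$. Also $X_t-x=O(\delta^{1/4})$ in every $L^q(\Omega)$.

Hence the linear map $\ell_t\circ\iota$ solves the corresponding equation in \eqref{eq:lift} up to forcing terms. In $L^q(\Omega)$ these are $O(\rho\,\delta^{N/2})$ in front of $dB$ and $O(\rho^2\delta^{N/2})$ in front of $dt$. The unforced solution with the same initial value is $v\mapsto\pi_y\Theta_tv$ in the first case and $v\mapsto(\pi(S_tv)\id)(y)$ in the second. By the Burkholder--Davis--Gundy inequality, for $q\ge2$ the difference $\Delta_t$ satisfies
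\[
\|\Delta_t\|_q^2\lesssim\delta^N+\int_{s'}^t\rho(r)^2\|\Delta_r\|_q^2\,dr .
\]
Gronwall's lemma gives $\|\Delta_t\|_q\lesssim\delta^{N/2}$. Taking $v=1$ proves \eqref{eq:appC}. Taking $v=e_k(t)$ and adding $J_t^{-1}R_k(t,X_t)$ proves \eqref{eq:appB}.
\end{proof}

Next we solve a control problem in $\fg$, up to a random factor $\chi$. The vector fields play no role in this step.

\begin{prop}\label{prop:control}
Let $D\ge1$ and $L\ge N\dim\fg$. Suppose that the Gram matrix of the $e^i$ is at least $\lambda\Id$ on each of the $L$ equal parts of $I'$, where $\lambda\in(0,1]$. There are $K=K(N,d)\ge1$ and a random variable $\chi\in[0,1]$ with $\E\chi\gtrsim\lambda^K$ such that the following holds. For each $v\in\fg$ there is an $L^2(I';\R^m)$-valued random variable $h$ with
\[
\sum_k\int_{I'}\Theta_te_k(t)\,h_k(t)\,dt=\chi v,\qquad\|h\|_{\bD^{1,q}}\lesssim|v|\quad\text{for all }q<\infty .
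\]
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $[s_1,s_2]$ be the union of $N$ consecutive parts $I_1,\dots,I_N$. The process $\Theta_{s_1,t}=\Theta_{s_1}^{-1}\Theta_t$ is independent of the past at time $s_1$. We claim that
\begin{equation}\label{eq:block}
\mathcal Q(\xi):=\sum_k\E\int_{s_1}^{s_2}\langle\xi,\Theta_{s_1,t}e_k(t)\rangle^2dt\gtrsim\lambda^{N^2}|\xi|^2,\qquad\xi=\xi_1+\dots+\xi_N\in\fg .
\end{equation}
Let $\cH_{r,t}$ solve $\partial_t\cH_{r,t}=\frac12\cH_{r,t}\sum_k\ad_{e_k(t)}^2$ with $\cH_{r,r}=\Id$. Variation of constants gives
\[
\Theta_{s_1,t}=\cH_{s_1,t}+\sum_k\int_{s_1}^t\Theta_{s_1,r}\ad_{e_k(r)}\cH_{r,t}\,dB_r^k .
\]
Iterating this identity yields the Wiener chaos expansion, which is finite by nilpotency. Keep only the chaos of order $r-1$, and restrict $t_i$ to $I_i$. Then
\[
\mathcal Q(\xi)\ge\sum_{k_1,\dots,k_r}\int_{I_1\times\dots\times I_r}\big\langle\xi,\cH_{s_1,t_1}\ad_{e_{k_1}(t_1)}\cH_{t_1,t_2}\cdots\cH_{t_{r-1},t_r}e_{k_r}(t_r)\big\rangle^2dt_1\cdots dt_r .
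\]
The maps $\cH-\Id$ are bounded and strictly raise the degree. The scalar product is therefore
\[
\big\langle\xi_r,[e_{k_1}(t_1),\dots,e_{k_r}(t_r)]\big\rangle+O\Big(\prod_{i\le r}|e(t_i)|\sum_{j>r}|\xi_j|\Big).
\]
The tensor product of the Gram matrices on $I_1,\dots,I_r$ is at least $\lambda^r\Id$, and the brackets of length $r$ span $\fg_r$. So the first term has $L^2$ norm at least $c\lambda^{r/2}|\xi_r|$. We obtain
\[
|\xi_r|\lesssim\lambda^{-N/2}\Big(\mathcal Q(\xi)^{1/2}+\sum_{j>r}|\xi_j|\Big),
\]
and \eqref{eq:block} follows by downward induction on $r$.

\textbf{Step 2.} Let $\cC=\sum_k\int_{I'}(\Theta_te_k)(\Theta_te_k)^\top dt$. We show that $\E\det\cC$ is bounded below by a power of $\lambda$.

Write $\mathsf m_j(A)$ for the sum of the principal $j\times j$ minors of $A$, with $\mathsf m_0=1$. Let $A,A'$ be nonnegative symmetric maps on $\fg$, and let $\xi$ be a unit eigenvector for the least eigenvalue of $A$. Then
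\begin{equation}\label{eq:minor}
\mathsf m_{j+1}(A+A')\gtrsim\mathsf m_j(A)\,\langle\xi,A'\xi\rangle,\qquad j<\dim\fg .
\end{equation}
Indeed, diagonalise $A$ and take the principal minor of $A+A'$ belonging to $\xi$ and to the $j$ largest eigenvalues of $A$. Its expansion in principal minors of $A'$ has nonnegative terms. One of them is the product of those $j$ eigenvalues with $\langle\xi,A'\xi\rangle$.

Let $\cC_j$ be the part of $\cC$ coming from the first $jN$ parts of $I'$, which end at a time $\tau_j$. Apply \eqref{eq:minor} to $\cC_j$ and $\cC_{j+1}-\cC_j$, with a measurable choice of $\xi$. Condition on the past at $\tau_j$ and use \eqref{eq:block} for the vector $\Theta_{\tau_j}^\top\xi$. With the Cauchy--Schwarz inequality we get
\[
\E\,\mathsf m_{j+1}(\cC_{j+1})\gtrsim\lambda^{N^2}\E\big[\mathsf m_j(\cC_j)|\Theta_{\tau_j}^{-1}|^{-2}\big]\ge\lambda^{N^2}\frac{(\E\,\mathsf m_j(\cC_j))^2}{\E[\mathsf m_j(\cC_j)|\Theta_{\tau_j}^{-1}|^2]} .
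\]
The denominator is bounded. Induction up to $j=\dim\fg$ gives $\E\det\cC\gtrsim\lambda^{K/2}$ for some $K=K(N,d)$.

\textbf{Step 3.} With $\operatorname{adj}$ denoting the adjugate, set
\[
\chi=\frac{\det\cC}{1+\det\cC},\qquad h_k(t)=\frac{\langle\Theta_te_k(t),\operatorname{adj}(\cC)v\rangle}{1+\det\cC}.
\]
The required identity holds because $\cC\operatorname{adj}(\cC)=\det\cC\cdot\Id$. The bound on $h$ follows from the bounds on $\Theta$, since the denominator is at least $1$. Finally,
\[
\E\chi\ge\frac{(\E\det\cC)^2}{\E[\det\cC\,(1+\det\cC)]}\gtrsim\lambda^K.\qedhere
\]
\end{proof}

\section{Gradient bounds}\label{sec:grad}

In this section $(\mathrm H_\kappa)$ is assumed on $I_0\times\R^d$, all times belong to $I_0$, and $\phi\in C_b^\infty$. Enlarging $N$, we may assume that $N\ge2\kappa+2$.

\begin{prop}\label{prop:step}
Let $\eta\in(0,\frac12)$. If $\delta=t-s$ is small enough, then for all $x$
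\[
|\nabla P_{s,t}\phi(x)|\le(1-\delta^\eta)\,\|\nabla\phi(X_t^{s,x})\|_2+C\delta^{-\kappa}\|\phi(X_t^{s,x})\|_2 .
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} Fix $L$ such that $L\ge N\dim\fg$ for every $D\le D_0$. Apply Lemma \ref{lem:good} to $[s,t]$ and $x$, with $\eta/(2K)$ in place of $\eta$. This gives an interval $I'=[s',t']$. Let $|y-x|\le\delta^{1/4}$. By \eqref{eq:appA} and $(\mathrm H_\kappa)$ we have $\smin(\pi_y)\gtrsim\delta^\kappa$, and in particular $D\ge1$.

Given a unit vector $\zeta\in\R^d$, choose $v\in\fg$ with $\pi_yv=\zeta$ and $|v|\lesssim\delta^{-\kappa}$. Let $\chi$ and $h$ be given by Proposition \ref{prop:control}, so that $\E\chi\gtrsim\delta^{\eta/2}$. Start all processes from $(s',y)$ and put
\[
\varrho=\zeta-\sum_k\int_{I'}J_r^{-1}U_k(r,X_r)\,h_k(r)\,dr .
\]
By \eqref{eq:appB}, $\|\varrho-(1-\chi)\zeta\|_4\lesssim\delta^{N/2-\kappa}\le\delta$. Since $\|1-\chi\|_2^2\le1-\E\chi$, we get $\|\varrho\|_2\le1-c\delta^{\eta/2}$ and $\|\varrho\|_4\lesssim1$.

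Let $\psi\in C_b^\infty$ and $F=M_{t'}\psi(X_{t'})$. Write $\partial_\zeta$ for the derivative in the starting point and $\bD_h=\langle\bD\,\cdot\,,h\rangle$. We have $\partial_\zeta X_{t'}-\bD_hX_{t'}=J_{t'}\varrho$. Writing $\E\,\partial_\zeta F=\E[\partial_\zeta F-\bD_hF]+\E[F\,\bD^*h]$, we obtain
\[
\partial_\zeta P_{s',t'}\psi(y)=\E\big[M_{t'}\nabla\psi(X_{t'})J_{t'}\varrho\big]+\E\big[(\partial_\zeta M_{t'}-\bD_hM_{t'}+M_{t'}\bD^*h)\,\psi(X_{t'})\big].
\]
Now $|M_{t'}||J_{t'}|=1+O(\delta^{1/2})$ in $L^4(\Omega)$. With a smaller $c$, it follows that
\begin{equation}\label{eq:goodstep}
|\nabla P_{s',t'}\psi(y)|\le(1-c\delta^{\eta/2})\|\nabla\psi(X_{t'})\|_2+C\delta^{-\kappa}\|\psi(X_{t'})\|_2 .
\end{equation}

\textbf{Step 2.} On any interval $[r,r']\subset[s,t]$, and from any starting point, differentiation under the expectation gives
\begin{equation}\label{eq:trivial}
|\nabla P_{r,r'}\psi|\le\E\big[|M_{r'}||J_{r'}||\nabla\psi(X_{r'})|\big]+C\|\psi(X_{r'})\|_2 .
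\end{equation}
Put $G_r(y)=\|\nabla\phi(X_t^{r,y})\|_2$ and $H_r(y)=\|\phi(X_t^{r,y})\|_2$. By the Markov property, $\|G_{r'}(X_{r'}^{r,y})\|_2=G_r(y)$, and likewise for $H$. Also $|P_{r,t}\phi|\lesssim H_r$. From \eqref{eq:trivial},
\begin{equation}\label{eq:trivial2}
|\nabla P_{r,t}\phi|\le(1+C\delta^{1/2})G_r+CH_r .
\end{equation}
Use this at $r=t'$, and apply \eqref{eq:goodstep} to $\psi=P_{t',t}\phi$. For $|y-x|\le\delta^{1/4}$ we get
\[
|\nabla P_{s',t}\phi(y)|\le(1-c\delta^{\eta/2})G_{s'}(y)+C\delta^{-\kappa}H_{s'}(y).
\]
For other $y$ we use \eqref{eq:trivial2}. Insert these bounds in \eqref{eq:trivial} on $[s,s']$, with $\psi=P_{s',t}\phi$. The event $|X_{s'}^{s,x}-x|>\delta^{1/4}$ has probability $O(\delta^\infty)$, so H\"older's inequality gives
\[
|\nabla P_{s,t}\phi(x)|\le(1-c\delta^{\eta/2}+C\delta^{1/2})G_s(x)+C\delta^{-\kappa}H_s(x).
\]
For small $\delta$ the first factor is at most $1-\delta^\eta$.
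\end{proof}

The contraction is weak. But $\eta$ is arbitrary, so iterating it costs only an arbitrarily small power of the time.

\begin{thm}\label{thm:grad}
For every $\kappa'>\kappa$ and all $s<t$ and $x$,
\[
|\nabla P_{s,t}\phi(x)|\lesssim(t-s)^{-\kappa'}\|\phi(X_t^{s,x})\|_2 .
\]
\end{thm}

\begin{proof}
Since $P_{s,t}=P_{s,r}P_{r,t}$, we may assume that $\tau_0=t-s$ is small. Choose $\theta>0$ and then $\eta\in(0,\frac12)$ with
\[
(1+\theta)\eta<\theta,\qquad(1+\theta)(\kappa+\eta)\le\kappa' .
\]
Set $\delta_i=\tau_i^{1+\theta}$ and $\tau_{i+1}=\tau_i-\delta_i$, so that $\tau_i\downarrow0$. Put
\[
H=\|\phi(X_t^{s,x})\|_2,\qquad A_i=\tau_i^{\kappa'}\big\|(\nabla P_{t-\tau_i,t}\phi)(X_{t-\tau_i}^{s,x})\big\|_2 .
\]
Proposition \ref{prop:step} on $[t-\tau_i,t-\tau_{i+1}]$ and the Markov property give
\[
A_i\le(1-\delta_i^\eta)(1-\tau_i^\theta)^{-\kappa'}A_{i+1}+C\tau_i^{\kappa'}\delta_i^{-\kappa}H\le\big(1-\tfrac12\delta_i^\eta\big)A_{i+1}+C\delta_i^\eta H .
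\]
Thus $A_i\le\max(A_{i+1},2CH)$. The gradients are bounded because $\phi\in C_b^\infty$, so $A_i\to0$. Hence $A_0\le2CH$.
\end{proof}

\begin{coroll}\label{cor:smooth}
For $\kappa'>\kappa$, $\nu\in\R$ and $\eps\ge0$,
\begin{equation}\label{eq:smooth}
\|P_{s,t}^*\|_{H^\nu\to H^{\nu+\eps}}\lesssim(t-s)^{-\kappa'\eps}.
\end{equation}
If $\zeta,\zeta'\in C_c^\infty(\R^d)$ have disjoint supports, then $\zeta P_{s,t}^*\zeta'$ is bounded from $H^{-l}$ to $H^l$ for every $l$, uniformly in $s<t$.
\end{coroll}

\begin{proof}
Theorem \ref{thm:grad} and Lemma \ref{lem:P}(i),(ii) give $\|P_{s,t}\|_{H^l\to H^{l+1}}\lesssim(t-s)^{-\kappa'}$ for integers $l\ge0$. By time reversal the same holds for $P_{s,t}^*$. Duality extends both bounds to negative integers. Interpolation with Lemma \ref{lem:P}(iii) proves \eqref{eq:smooth} for $\eps\le1$, and subdividing $[s,t]$ proves it for larger $\eps$.

The diffusion travels a fixed distance with probability $O((t-s)^\infty)$. By H\"older's inequality and Lemma \ref{lem:P}(i), the norm of $\zeta'P_{s,t}\zeta$ on $L^2$ is $O((t-s)^\infty)$. Take adjoints, and interpolate with the bound from $H^{-2l}$ to $H^{2l}$ given by \eqref{eq:smooth}.
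\end{proof}

\section{H\"ormander-type results}\label{sec:hor}

\subsection{Hypoellipticity}

\begin{thm}\label{thm:hypo}
Let $\kappa(z)<\infty$ and $0\le\eps<1/\kappa(z)$. Then \eqref{eq:sub} holds near $z$. Moreover, let $u$ solve \eqref{eq:RPDE} on an open cylinder $Q\ni z$.
\begin{enumerate}
\item[(i)] If $f\in L^2_{\rm loc}H^\nu_{\rm loc}(Q)$, then $u\in L^2H^{\nu+\eps}$ near $z$.
\item[(ii)] If $f\in L^2_{\rm loc}H^\nu_{\rm loc}(Q)$ for all $\nu$, then near $z$ the function $u_t$ is smooth for every $t$, and all its space derivatives are jointly continuous.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:reduce} it suffices to treat \eqref{eq:red}. Write $z=(t_0,x_0)$. Choose $\kappa<\kappa'$ with $\kappa'\eps<1$ such that $(\mathrm H_\kappa)$ holds on a neighbourhood $I_0\times B(x_0,3r)$ of $z$.

Add to the $U_k$ the fields $\psi\partial_1,\dots,\psi\partial_d$, where $\psi$ is smooth, vanishes on $B(x_0,r)$ and equals $1$ outside $B(x_0,2r)$. This does not change the equation on $I_0\times B(x_0,r)$. It can only increase $\Lambda_N$, and it gives $\Lambda_N\ge|I|^{1/2}|\xi|$ outside $B(x_0,2r)$. So $(\mathrm H_\kappa)$ now holds on $I_0\times\R^d$, and Corollary \ref{cor:smooth} applies.

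Suppose that $w$ has compact support in $I_0\times B(x_0,r)$ and solves $\partial_tw=\cA_t^*w+G$ in some $H^{-l}$. Differentiating $s\mapsto\langle w_s,P_{s,t}\phi\rangle$ with the help of \eqref{eq:kolm} gives Duhamel's formula
\[
w_t=\int_{s<t}P_{s,t}^*G_s\,ds .
\]
Since $\kappa'\eps<1$, estimate \eqref{eq:smooth} and Young's inequality show that this integral maps $L^2H^\nu$ boundedly into $L^2H^{\nu+\eps}$. This proves \eqref{eq:sub}.

Now let $v$ be any solution near $z$. Take cutoffs $\zeta_0(t)$ and $\zeta_1(x)$ with small supports, equal to $1$ near $t_0$ and near $x_0$. For $w=\zeta_0\zeta_1v$ we have
\[
G=\zeta_0\zeta_1g+\zeta_0'\zeta_1v-\zeta_0[\cA_t^*,\zeta_1]v .
\]
The last two terms are bounded in some $H^{-l}$. One vanishes near $t_0$ and the other vanishes near $x_0$. By Corollary \ref{cor:smooth}, their contributions to $w_t$ are bounded in every Sobolev space on a fixed neighbourhood of $z$. The first term contributes an element of $L^2H^{\nu+\eps}$, which proves (i).

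In case (ii) the contribution of the first term is bounded in every $H^\nu$, by Lemma \ref{lem:P}(iii). So near $z$ all space derivatives of $v_t$ are bounded uniformly in $t$. Weak continuity in time then gives their joint continuity.
\end{proof}

\subsection{The optimal gain}

\begin{thm}\label{thm:sharp}
For every $z\in(0,T)\times\R^d$ we have $\eps(z)=1/\kappa(z)$, where $1/\infty=0$.
\end{thm}

The proof uses an uncertainty principle for near-critical values of polynomial maps, proved in Appendix \ref{app:thin}.

\begin{lemma}\label{lem:thin}
Let $F:\R^l\to\R^d$ be a polynomial map of degree at most $N$, and let $\lambda>0$. Suppose that $\smin(\nabla F)\le\lambda$ on $[-1,1]^l$, and put $E=F([-1,1]^l)$. Then for $\eps>0$ and $w\in H^\eps(\R^d)$,
\[
\|w\|_{L^2}\le C\lambda^\eps\|w\|_{H^\eps}+2\|w\|_{L^2(\R^d\setminus E)},\qquad C=C(l,d,N,\eps).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
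Theorem \ref{thm:hypo} gives $\eps(z)\ge1/\kappa(z)$. For the converse we work with \eqref{eq:red}. Suppose that \eqref{eq:sub} holds near $z=(t_0,x_0)$ with some $\eps>1/\kappa(z)$. Fix $\kappa$ with $1/\eps<\kappa<\kappa(z)$, an integer $N\ge2\kappa+2$, and $\eta>0$ such that
\[
\theta:=\eps\big(\kappa-(2N+1)\eta\big)-1>0 .
\]
Condition $(\mathrm H_\kappa)$ fails on every neighbourhood of $z$. So there is a sequence of intervals $I=[s,s+\delta]$, points $x$ and unit vectors $\xi$ such that $I\times\{x\}$ shrinks to $z$ and $\Lambda_N(I,x,\xi)\le\delta^\kappa$. All estimates below are uniform along this sequence. Apply Lemma \ref{lem:good} with $L=1$. By \eqref{eq:appA}, $\smin(\pi_x)\lesssim\delta^\kappa$.

\textbf{Step 1.} We show that the diffusion stays in a thin set. Consider the map $\Xi(Y)=(\pi(\exp Y)\id)(x)$ from $\fg$ to $\R^d$, which is polynomial of degree at most $N$. The derivative of $\exp$ at $Y$ in the direction $Y'$ is $v\exp Y$, where $v=\sum_{j\ge0}\ad_Y^jY'/(j+1)!\in\fg$. With $G=\pi(\exp Y)\id$ we therefore have
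\[
\nabla\Xi(Y)Y'=\nabla G(x)\,\pi_xv+O\big(\delta^{N/2}|v||\exp Y|\big).
\]
Each of $|v|/|Y'|$, $|\exp Y|$ and $|\nabla G(x)|$ is $O((1+|Y|)^N)$. Since $\smin$ is the distance to the maps of rank less than $d$, it follows that
\[
\smin(\nabla\Xi(Y))\lesssim\delta^\kappa(1+|Y|)^{2N}.
\]
Thus $F(Y,y)=\Xi(\delta^{-\eta}Y)+\delta^\kappa y$, defined on $\fg\times\R^d$, satisfies the hypothesis of Lemma \ref{lem:thin} with $\lambda=C\delta^{\kappa-(2N+1)\eta}$. Let $E$ be the corresponding set.

Let $t\in I$ and $|y-x|\le\delta^N$. By \eqref{eq:appC}, $X_t^{s,y}-\Xi(\log S_t)=O(\delta^{\kappa+1})$ in every $L^q(\Omega)$. All moments of $\log S_t$ are bounded. Markov's inequality gives
\begin{equation}\label{eq:trapped}
\mathbb P\big(X_t^{s,y}\notin E\cap B(x,\delta^{1/4})\big)=O(\delta^\infty).
\end{equation}

\textbf{Step 2.} We build an approximate solution concentrated on $E$. Let $\phi$ be a fixed smooth probability density on the unit ball, rescaled to $B(x,\delta^N)$. Put $v_t=P_{s,t}^*\phi$ for $t\in I$. Then $\partial_tv=\cA_t^*v$ and
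\[
\int v_t\psi=\int\phi(y)\,\E\big[M_t\psi(X_t^{s,y})\big]dy,\qquad M_t>0 .
\]
So $v_t\ge0$ and $\int v_t=1+O(\delta^{1/2})$. By \eqref{eq:trapped}, the mass of $v_t$ outside $E\cap B(x,\delta^{1/4})$ is $O(\delta^\infty)$. By Lemma \ref{lem:P}(iii), $\|v_t\|_{L^2}\lesssim\delta^{-Nd/2}$, and each Sobolev norm of $v_t$ is bounded by a power of $1/\delta$.

Let $w=\zeta v$, where $\zeta$ is a fixed cutoff with small support and equal to $1$ near $x_0$. Interpolating between the bounds above gives, uniformly in $t\in I$,
\[
\|w_t\|_{L^2}\gtrsim1,\qquad\|w_t\|_{L^2(\R^d\setminus E)}+\|(\partial_t-\cA_t^*)w_t\|_{L^2}=O(\delta^\infty).
\]

\textbf{Step 3.} Let $I_j$ be concentric with $I$ and of length $2^{-j}\delta$, and put $A_j=\|w\|_{L^2(I_j\times\R^d)}$. Take $\zeta_j\in C_c^\infty(I_j)$ equal to $1$ on $I_{j+1}$, with $|\zeta_j'|\le C_j/\delta$. Apply Lemma \ref{lem:thin} at each time, and then \eqref{eq:sub} to $\zeta_jw$. This gives
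\[
A_{j+1}\le C\lambda^\eps\|\zeta_jw\|_{L^2H^\eps}+O(\delta^\infty)\le C_j\lambda^\eps\delta^{-1}A_j+O(\delta^\infty)\le C_j\delta^\theta A_j+O(\delta^\infty).
\]
For each fixed $j$ we conclude that $\delta^{1/2}\lesssim A_j\lesssim\delta^{j\theta-Nd/2}$. If $j$ is large, this is false as $\delta\to0$.
\end{proof}

\begin{rmk}
The supremum defining $\eps(z)$ need not be attained. Take Brownian $Y$ in Remark \ref{rmk:example}, so that $\eps(z)=1$. By Chung's law of the iterated logarithm, for fixed $s$ there are almost surely intervals $I=[s,s+\delta]$ with $\delta\to0$ and $\osc_IY=o(\delta^{1/2})$. Conjugation by $\Phi_{s,t}$ turns the operator into $\partial_t-\frac12(\partial_1-(Y_t-Y_s)\partial_2)^2$. Apply it to
\[
v=\zeta_0\big(\tfrac{t-s}\delta\big)\,\zeta_1(\delta^{-1/2}x_1)\,\zeta_2(x_2)\cos(\lambda x_2),\qquad\lambda=(\delta^{1/2}\osc_IY)^{-1},
\]
with fixed cutoffs $\zeta_i$. The result has norm $O(\delta^{-1}\|v\|_{L^2L^2})$. But $\|v\|_{L^2H^1}\gtrsim\lambda\|v\|_{L^2L^2}$ and $\lambda\delta\to\infty$. So \eqref{eq:sub} fails for $\eps=1$.

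Note also that Theorem \ref{thm:sharp} characterises subelliptic estimates. We do not claim that $\kappa(z)<\infty$ is necessary for hypoellipticity without a gain.
\end{rmk}

\subsection{Computation of the bracket exponent}\label{sec:compute}

We return to \eqref{eq:RPDE}, and begin with the condition used in \cite{Kr1,Kr2}.

\begin{prop}\label{prop:krylov}
Suppose that, for all $(t,x)$ near $z$ and all $\xi$,
\[
\sum_{r\le N}\sum_{k_1,\dots,k_r}\big|\xi\cdot[\sigma_{k_1}(t),\dots,\sigma_{k_r}(t)](x)\big|\ge c|\xi|
\]
with $c>0$. Then $\eps(z)\ge2/N$, whatever $b$, $\beta$ and $\bZ$ are.
\end{prop}

\begin{proof}
The hypothesis passes to the fields $U_k$. Fix $I$, $x$ and a unit vector $\xi$. The $N$-jets of the $U_k(t)$ at $x$ lie in a fixed bounded set of a finite-dimensional space. Cover this set by finitely many balls of small fixed radius. One ball contains the jets for all $t$ in a set $A\subset I$ with $|A|\gtrsim|I|$.

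Pick $t\in A$, and $k_1,\dots,k_r$ for which $|\xi\cdot[U_{k_1}(t),\dots,U_{k_r}(t)](x)|\gtrsim1$. If the radius is small, then $|\xi\cdot[U_{k_1}(t_1),\dots,U_{k_r}(t_r)](x)|\gtrsim1$ on all of $A^r$. So $\Lambda_N\gtrsim|I|^{N/2}$, and $\kappa(z)\le N/2$.
\end{proof}

The path $Z$ is \emph{$\theta$-H\"older rough} if $\osc_I(v\cdot Z)\gtrsim|I|^\theta|v|$ for all intervals $I\subset[0,T]$ and all $v\in\R^n$. This is equivalent to \cite[Definition 6.7]{FH}, which is the notion used in \cite{BCN}.

\begin{thm}\label{thm:auto}
Let $b$ and $\sigma_k$ be independent of time, and let $(t,x)\in(0,T)\times\R^d$.
\begin{enumerate}
\item[(i)] For every $\bZ$ we have $\kappa(t,x)\ge r_\alpha(x)$. In particular, $\eps(t,x)=0$ if H\"ormander's condition fails at $x$.
\item[(ii)] If $Z$ is $\theta$-H\"older rough with $\theta<\min(2\alpha,1)$, and H\"ormander's condition holds at $x$, then $\kappa(t,x)<\infty$.
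\item[(iii)] Let $H\in(0,1)$. If \eqref{eq:sig} holds for every $\alpha<H$, and $Z$ is $\theta$-H\"older rough for every $\theta>H$, then $\kappa(t,x)=r_H(x)$.
\end{enumerate}
\end{thm}

We need a version in several time variables of the deterministic Norris lemma of Hairer and Pillai \cite{HP}. Its proof is in Appendix \ref{app:norris}.

\begin{lemma}\label{lem:norris}
Let $\theta<\min(2\alpha,1)$ and $R\ge1$. Suppose that on $[0,1]$ we have $|\bZ^w_{s,t}|\le R|t-s|^{\|w\|_\alpha}$ for $|w|\le M$, and $\osc_I(v\cdot Z)\ge R^{-1}|I|^\theta|v|$ for all $I$ and $v$. Let
\[
y(t_1,\dots,t_r)=\sum_{|w_1|,\dots,|w_r|\le M}\ell_{w_1,\dots,w_r}\,\bZ^{w_1}_{0,t_1}\cdots\bZ^{w_r}_{0,t_r},\qquad|\ell_{w_1,\dots,w_r}|\le1 .
\]
Then, for all words $w_1,\dots,w_r$ of length at most $M_0\le M$,
\[
\|y\|_{L^2([0,1]^r)}\ge c\,\big(|\ell_{w_1,\dots,w_r}|/R\big)^K .
\]
The exponent $K$ depends only on $\alpha,\theta,r,M_0$. The constant $c>0$ depends also on $M$ and $n$.
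\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:auto}]
In cases (i) and (ii) put $H=\alpha$. Consider the fields
\[
V=[\ad_{w_1}\sigma_{k_1},\dots,\ad_{w_r}\sigma_{k_r}],\qquad\text{of weight }\operatorname{wt}(V)=\frac r2+\sum_i\|w_i\|_H .
\]
By the Jacobi identity, those of a given weight have the same linear span as the brackets \eqref{eq:brackets} of that weight.

For $I=[s,s+\delta]$, rescale the driver to $[0,1]$ by $\tilde\bZ^w_{\tau,\tau'}=\delta^{-\|w\|_H}\bZ^w_{s+\delta\tau,s+\delta\tau'}$. For a point $x'$, a unit vector $\xi$ and $\mathbf k=(k_1,\dots,k_r)$, let $y_{\mathbf k}$ be the function of Lemma \ref{lem:norris} for $\tilde\bZ$, with coefficients
\[
\ell_{w_1,\dots,w_r}=\delta^{\operatorname{wt}(V)}\,\xi\cdot V(x').
\]
These are at most $1$ in modulus for small $\delta$. Inserting \eqref{eq:euler2} in \eqref{eq:Lambda} gives
\begin{equation}\label{eq:Lexp}
\Lambda_N(I,x',\xi)=\Big(\sum_{r\le N}\sum_{\mathbf k}\|y_{\mathbf k}\|^2_{L^2([0,1]^r)}\Big)^{1/2}+O(\delta^{M\alpha}).
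\end{equation}

(i) Let $\kappa<r_\alpha(x)$. Take $x'=x$, and $\xi$ orthogonal to all $V(x)$ of weight at most $\kappa$. The $\tilde\bZ^w$ are bounded, so \eqref{eq:Lexp} with large $M$ gives $\Lambda_N\lesssim\delta^\kappa$ for every $N$. Hence $\kappa(t,x)\ge\kappa$.

For the upper bounds we may assume $r_H(x)<\infty$. Fix $d$ fields $V$ of weight at most $r_H(x)$ which are independent at $x$. Let $N$ and $M_0$ bound the numbers $r$ and the lengths $|w_i|$ occurring in them. For every $x'$ near $x$ and every unit $\xi$, one of the corresponding coefficients satisfies $|\ell_{w_1,\dots,w_r}|\gtrsim\delta^{r_H(x)}$.

(ii) The path $\tilde\bZ$ satisfies the hypotheses of Lemma \ref{lem:norris} with $R=C_M/\delta$. So the main term in \eqref{eq:Lexp} is at least $c_M\delta^\kappa$, for some $\kappa$ that does not depend on $M$. Choosing $M>\kappa/\alpha$ gives $(\mathrm H_\kappa)$ near $(t,x)$.

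(iii) For $\alpha<H$ we have $r_\alpha\ge(\alpha/H)r_H$. So (i) gives $\kappa(t,x)\ge r_H(x)$.

For the reverse inequality, fix $\alpha<H<\theta<\min(2\alpha,1)$, and $M\ge M_0$ with $M\alpha>r_H(x)+1$. Let $\eta>0$. Using the assumptions with exponents close enough to $H$, we see that $\tilde\bZ$ satisfies the hypotheses of Lemma \ref{lem:norris} for these fixed $\alpha,\theta,M$, with $R=C_\eta\delta^{-\eta}$. Divide $y_{\mathbf k}$ by its largest coefficient, and apply the lemma with $M_0=M$. The main term in \eqref{eq:Lexp} is then at least $c_\eta\delta^{r_H(x)+K\eta}$, where $K$ does not depend on $\eta$. Letting $\eta\to0$ gives $\kappa(t,x)\le r_H(x)$.
\end{proof}

The canonical lift of fractional Brownian motion with $H\in(\frac14,\frac12]$ almost surely satisfies the hypotheses of (iii). See \cite[Chapter 15]{FV} for \eqref{eq:sig} and \cite{HP,CHLT} for H\"older roughness. The exceptional null set depends neither on the equation nor on the point.

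\begin{coroll}\label{cor:SPDE}
Let $b$ and $\sigma_k$ be independent of time, and let H\"ormander's condition hold at every point of an open set $O$.
\begin{enumerate}
\item[(i)] Let $W$ be an $n$-dimensional Brownian motion. Let $u$ be a continuous adapted process in $H^{-l}_{\rm loc}(O)$, for some $l$, which solves
\[
du=(\cL_t^*u+f)\,dt+\sum_j\Gamma_j^*u\circ dW^j\qquad\text{on }(0,T)\times O .
\]
Assume that $f$ is progressively measurable, with paths in $L^2H^\nu_{\rm loc}$. Then almost surely $u\in L^2H^{\nu+\eps}$ near each $(t,x)$, for every $\eps<1/r_{1/2}(x)$. If the assumption on $f$ holds for all $\nu$, then $u$ is almost surely smooth in space, with jointly continuous derivatives.
\item[(ii)] Let $\alpha\in(\frac13,\frac12]$, and let $\bZ$ be geometric and $\theta$-H\"older rough with $\theta<2\alpha$. For any starting point and any $t\in(0,T)$, the law of the solution $X_t$ of \eqref{eq:RSDE} has a smooth density on $O$.
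\end{enumerate}
\end{coroll}

\begin{proof}
By Theorems \ref{thm:hypo} and \ref{thm:auto}, we only have to check that these objects solve \eqref{eq:RPDE}.

(i) Let $\bZ$ be the Stratonovich lift of $W$, so that $\Psi$ is the stochastic flow of $\beta$. The process $\phi_t=\cT_{s,t}^{-1}\phi$ satisfies $d\phi_t=-\sum_j\Gamma_j\phi_t\circ dW^j$ \cite[Section 6.1]{Kun}. Stop it before its support leaves a compact subset of $O$. In the product rule for $\langle u_t,\phi_t\rangle$ the stochastic integrals cancel, which leaves \eqref{eq:transported}. This holds almost surely for all rational $s$ and a countable dense family of $\phi$. By continuity it holds locally for all $s$ and $\phi$. As shown in the proof of Proposition \ref{prop:reduce}, $u$ then solves \eqref{eq:RPDE}.

(ii) Take expectations in the rough It\^o formula \cite[Theorem 4.13]{FHL} for $\phi(X_t)$. The expectation of the rough stochastic integral over $[s,t]$ differs from that of its two-term expansion by $O(|t-s|^{3\alpha})$ \cite[Theorem 3.4]{FHL}. So the laws of $X_t$ satisfy Definition \ref{def:sol}, with $f$, $a_k$ and $\mu_j$ equal to zero.
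\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:thin}}\label{app:thin}

We first show that every axis-parallel cube $Q$ of side $\ell$ satisfies
\begin{equation}\label{eq:thin}
|E\cap Q|\le C(l,d,N)\,\lambda\,\ell^{d-1}.
\end{equation}
We use three facts of semialgebraic geometry \cite[Chapters 3, 6, 7]{vdD}.
\begin{enumerate}
\item[(a)] A semialgebraic family of surjections has a semialgebraic family of sections.
\item[(b)] Outside a null set, a semialgebraic subset of $\R^d$ is open and a semialgebraic map on it is $C^1$.
\item[(c)] In a semialgebraic family of real functions of one variable, each domain splits into a uniformly bounded number of points and intervals, on each of which the function is $C^1$ and monotone.
\end{enumerate}

Treat the coefficients of $F$ as parameters. By (a) there is $G:E\to[-1,1]^l$ with $F\circ G=\id$. By (b), $\nabla F(G)\nabla G=\Id$ almost everywhere on $E$. Transposing, and testing with a unit vector $\xi$ for which $|\nabla F(G)^\top\xi|\le\lambda$, we get $1\le\lambda|\nabla G|$.

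Apply (c) to the restrictions of the components $G^j$ to lines parallel to the $i$-th axis. Since $|G^j|\le1$, the integral of $|\partial_iG^j|$ along such a line is bounded in terms of $l,d,N$. By Fubini's theorem,
\[
|E\cap Q|\le\lambda\int_{E\cap Q}|\nabla G|\le C\lambda\,\ell^{d-1},
\]
which is \eqref{eq:thin}.

Now fix a Schwartz function $k$ with $\hat k=1$ near the origin, and put $k_\ell=\ell^{-d}k(\cdot/\ell)$. Tiling $\R^d$ by cubes of side $\ell$ and using \eqref{eq:thin}, we find $\sup_y\int_E|k_\ell(x-y)|\,dx\le C\lambda/\ell$. The Cauchy--Schwarz inequality and Plancherel's theorem give, respectively,
\[
\|k_\ell*w\|_{L^2(E)}\le C(\lambda/\ell)^{1/2}\|w\|_{L^2},\qquad\|w-k_\ell*w\|_{L^2}\le C\ell^\eps\|w\|_{H^\eps}.
\]
Choose $\ell$ to be a multiple of $\lambda$ so large that $C(\lambda/\ell)^{1/2}\le\frac12$. Then
\[
\|w\|_{L^2}\le\|w\|_{L^2(\R^d\setminus E)}+C\lambda^\eps\|w\|_{H^\eps}+\tfrac12\|w\|_{L^2},
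\]
and the lemma follows. \qed

\section{Proof of Lemma \ref{lem:norris}}\label{app:norris}

Below, the constants $C$ may depend on $M$, but the exponents $K$ do not. Both may change from line to line.

First let $r=1$. For a word $v$ put $y^v_t=\sum_w\ell_{wv}\bZ^w_{0,t}$, where $\ell$ vanishes on words longer than $M$. Let $m_v=\sup_t|y^v_t|$. Then $y^\emptyset=y$, $y^v_0=\ell_v$ and $m_v\le CR$. Chen's relation gives
\begin{equation}\label{eq:chen}
y^v_t-y^v_s=\sum_{w\ne\emptyset}y^{wv}_s\,\bZ^w_{s,t}.
\end{equation}
In particular, each $y^v$ is $\alpha$-H\"older with constant $CR^2$.

Let $[s,s+\tau]\subset[0,1]$. For $t$ in this interval, all terms in \eqref{eq:chen} other than those with $w\in\{1,\dots,n\}$ are $O(R^2\tau^{\min(2\alpha,1)})$. The roughness assumption gives
\[
|y^{jv}_s|\le CR^3\big(m_v\tau^{-\theta}+\tau^{\min(2\alpha,1)-\theta}\big),\qquad1\le j\le n .
\]
Points $s>1-\tau$ are covered by H\"older continuity, at the cost of a term $CR^2\tau^\alpha$. Optimising over $\tau\in(0,1]$, we obtain
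\begin{equation}\label{eq:letter}
m_{jv}\le CR^Km_v^{1/K}
\end{equation}
for $1\le j\le n$.

For the letter $0$, take $t=s+\tau$ in \eqref{eq:chen}. Apart from $w=0$ and the words of length at most $p$ without a letter $0$, every nonempty word has $\|w\|_\alpha\ge\min(1+\alpha,(p+1)\alpha)=:1+\mu$, and $\mu>0$. Hence
\[
|y^{0v}_s|\le\tau^{-1}\Big(2m_v+R\sum_{1\le|w|\le p,\ 0\notin w}m_{wv}\Big)+CR^2\tau^\mu .
\]
The sum is controlled by $p$ applications of \eqref{eq:letter}. Optimising as before gives \eqref{eq:letter} for $j=0$ too. Induction on the length of $w$ now yields
\[
|\ell_w|\le CR^K(\sup|y|)^{1/K},\qquad|w|\le M_0 .
\]

For general $r$, put
\[
y_i(t_1,\dots,t_i)=\sum_{v_1,\dots,v_i}\ell_{v_1,\dots,v_i,w_{i+1},\dots,w_r}\,\bZ^{v_1}_{0,t_1}\cdots\bZ^{v_i}_{0,t_i}.
\]
Thus $y_r=y$ and $y_0=\ell_{w_1,\dots,w_r}$. As a function of $t_i$, the function $y_i$ has coefficients bounded by $CR^r$, and its coefficient at $w_i$ is $y_{i-1}$. After normalisation, the case $r=1$ gives $\sup|y_{i-1}|\le CR^K(\sup|y_i|)^{1/K}$. Therefore
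\[
\sup|y|\ge c\,\big(|\ell_{w_1,\dots,w_r}|/R\big)^K .
\]
Finally, $y$ is $\alpha$-H\"older with constant $CR^r$. So $|y|\ge\frac12\sup|y|$ on a cube in $[0,1]^r$ of side $c(R^{-r}\sup|y|)^{1/\alpha}$. This gives the bound in $L^2$. \qed

\end{document}
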